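\documentclass[oneside, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sY}{\mathsf{Y}}

\title[Averaged test vectors and subconvexity]{Averaged test vectors and a uniform subconvexity bound for triple product L-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the central values of triple product L-functions over a number field, uniformly in all three representations and with no restriction on their local components. For fixed $\pi_3$ the bound reads
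$$L(\pi_1\otimes\pi_2\otimes\pi_3,\tfrac12)\ll_{\pi_3,\epsilon}C(\pi_1\otimes\pi_2)^{\frac12+\epsilon}\left(\frac{C(\pi_1\otimes\pi_2)}{C(\pi_2\otimes\tilde\pi_2)}\right)^{-\frac{25}{384}}.$$
This removes the local hypotheses from theorems of Hu--Michel--Nelson and Ye, and gives an explicit exponent. The main ingredient is an averaged lower bound for local triple product integrals, valid for every local field and every quaternion algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Subconvexity problems for triple product L-functions}

Let $\mathbb F$ be a number field with adele ring $\mathbb A$. Let $\pi_1,\pi_2,\pi_3$ be unitary automorphic representations of $\GL_2(\mathbb A)$ whose central characters satisfy $\omega_1\omega_2\omega_3=1$. The subconvexity problem is to lower the exponent $\frac14$ in the bound
$$L(\pi_1\otimes\pi_2\otimes\pi_3,\tfrac12)\ll C(\pi_1\otimes\pi_2\otimes\pi_3)^{\frac14+\epsilon},$$
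where $C$ denotes the analytic conductor. When $\pi_3$ is Eisenstein, the left side is the squared modulus of a Rankin--Selberg L-value.

The period method of \cite{Ve10, MV10} treats a single varying representation. Explicit exponents are given in \cite{Za20, BJN23, HY26}, among others. When $\pi_1$ and $\pi_2$ vary together the conductor may drop, the extreme being the QUE-like case $C(\pi_1\otimes\pi_2)\asymp C(\pi_2\otimes\tilde\pi_2)$. Hu, Michel and Nelson \cite{HMN22} saved a power of the ratio of these two conductors in the level aspect. They assume trivial central characters, and coprime levels for $\pi_2$ and $\pi_3$. Miao \cite{Mia25} obtained the exponent $\frac{15}{896}$ in that setting, for spherical archimedean components. Ye \cite{Ye25} included the spectral aspect, proving
\begin{equation}\label{eq:Ye}
L(\pi_1\otimes\pi_2\otimes\pi_3,\tfrac12)\ll_{\pi_3,\epsilon}C(\pi_1\otimes\pi_2)^{\frac12+\epsilon}\left(\frac{C(\pi_1\otimes\pi_2)}{C(\pi_2\otimes\tilde\pi_2)}\right)^{-\delta_0}
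\end{equation}
for an unspecified $\delta_0>0$. There the central characters are trivial, $\pi_1$ and $\pi_2$ are principal series at infinity, and $\pi_3$ is fixed and spherical at every place.

We remove these hypotheses and let all three representations vary. For a place $v$, put
\begin{equation}\label{eq:defQ}
T_{i,v}=C(\pi_{i,v}\otimes\tilde\pi_{i,v})^{1/2},\qquad Q_v=\max\left\{C(\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v})^{1/4},\ T_{2,v}T_{3,v}\right\},
\end{equation}
and let $T_i=\prod_vT_{i,v}$ and $Q=\prod_vQ_v$. Let $\vartheta\le\frac7{64}$ be a bound towards the Ramanujan conjecture for $\GL_2$ over $\mathbb F$, and set
$$\delta=\frac{1-2\vartheta}{6}.$$
By \cite{BB11} one may take $\vartheta=\frac7{64}$, which gives $\delta=\frac{25}{192}$.

\begin{theorem}\label{thm:main}
Let $\pi_1,\pi_2$ be unitary cuspidal representations of $\GL_2(\mathbb A)$. Let $\pi_3$ be unitary cuspidal, or equal to $\chi_1\boxplus\chi_2$ for unitary Hecke characters $\chi_1,\chi_2$. If $\omega_1\omega_2\omega_3=1$, then
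\begin{equation}\label{eq:main}
L(\pi_1\otimes\pi_2\otimes\pi_3,\tfrac12)\ll_{\mathbb F,\epsilon}Q^{1+\epsilon}\left(\frac{Q}{T_2T_3}\right)^{-\delta}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Under the same assumptions,
$$L(\pi_1\otimes\pi_2\otimes\pi_3,\tfrac12)\ll_{\mathbb F,\epsilon}C(\pi_3)^{3}\,C(\pi_1\otimes\pi_2)^{\frac12+\epsilon}\left(\frac{C(\pi_1\otimes\pi_2)}{C(\pi_2\otimes\tilde\pi_2)}\right)^{-\frac{25}{384}}.$$
In particular, with polynomial dependence on $t$ and $C(\omega_1\omega_2)$,
$$L(\pi_1\otimes\pi_2,\tfrac12+it)\ll C(\pi_1\otimes\pi_2)^{\frac14+\epsilon}\left(\frac{C(\pi_1\otimes\pi_2)}{C(\pi_2\otimes\tilde\pi_2)}\right)^{-\frac{25}{768}}.$$
\end{corollary}

In the setting of \cite{HMN22, Mia25} one has $Q\asymp C(\pi_1\otimes\pi_2\otimes\pi_3)^{1/4}$, and their parameter $P$ has size $(Q/T_2T_3)^2$. So \eqref{eq:main} improves the saving $P^{-15/896}$ to $P^{-25/384}$. In the following classical case, three forms vary and the conductor may drop.

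\begin{theorem}\label{thm:levelone}
Let $F_1,F_2,F_3$ be Hecke cusp forms for $\mathrm{SL}_2(\mathbb Z)$. Put $\nu_j=\frac{k_j-1}2$ if $F_j$ is holomorphic of weight $k_j$, and $\nu_j=i\lambda_j$ if $F_j$ is a Maass form of eigenvalue $\frac14+\lambda_j^2$. Fix $\eta>0$. Then
$$L(F_1\times F_2\times F_3,\tfrac12)\ll_\eta C(F_1\times F_2\times F_3)^{\frac14-\frac{\eta}{62}}$$
whenever $\min_\pm|\nu_1\pm\nu_2|\ge|\nu_3|\max_j|\nu_j|^\eta$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} falls short of subconvexity for all triples. It saves nothing when $Q\asymp T_2T_3$, so the QUE-like case is not covered. It also loses against convexity at places where $T_{2,v}T_{3,v}$ is the larger term in \eqref{eq:defQ}.

Two recent results on Rankin--Selberg L-functions are not contained in ours. Humphries and Yang \cite{HY26} save $C(\pi_1)^{1/64}$ for fixed $\pi_2$, uniformly in the central characters. We save $C(\pi_1)^{25/384}$, but for bounded $C(\omega_1\omega_2)$. Wang \cite{Wan26} treats two level one Maass forms whose spectral parameters have size $T$ and differ by at least $T^{1/3+\epsilon}$. That bound is the stronger one in most of its range.
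\end{remark}

\subsection{Test vectors for local triple product periods}

The proofs in \cite{HMN22, Ye25} go through a test vector conjecture. It asks for a lower bound on one local period and for upper bounds on a family of others. We do not prove that conjecture as stated. We replace it by a single lower bound, which can be established in full generality.

Let $F=\mathbb F_v$, let $D$ be a quaternion algebra over $F$, and let $G=D^\times/F^\times$. Let $\pi_1,\pi_2,\pi_3$ be irreducible unitary representations of $D^\times$ with $\omega_1\omega_2\omega_3=1$, generic and $\vartheta$-tempered if $D$ is split. In local statements, $T_i$ and $Q$ are the quantities \eqref{eq:defQ} for the Jacquet--Langlands transfers. For smooth vectors $\varphi_i\in\pi_i$, put
$$I^T(\varphi_1,\varphi_2,\varphi_3)=\int_G\prod_{i=1}^3\langle g\varphi_i,\varphi_i\rangle\,dg,\qquad \J(\varphi_2,\varphi_3)=\sup_{\|\varphi_1\|=1}|I^T(\varphi_1,\varphi_2,\varphi_3)|.$$
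The remaining notation is fixed in \S\ref{sec:notation}.

\begin{theorem}\label{thm:local}
Suppose that $I^T$ is not identically zero. Then there are smooth unit vectors $\varphi_2\in\pi_2$, $\varphi_3\in\pi_3$ and a number $1\le H\ll_\epsilon Q^{1+\epsilon}/T_2T_3$ such that
\begin{equation}\label{eq:local}
\int_{\|g\|\le H}\J(\varphi_2,g\varphi_3)\,dg\gg_\epsilon\frac{Q^{-\epsilon}}{T_2T_3}.
\end{equation}
If $D$ is split, the Whittaker functions of $\varphi_2$ and $\varphi_3$ also satisfy
\begin{equation}\label{eq:moderate}
\int_{F^\times}|W(a(y)k)|^2|y|_F\,d^\times y\ll_\epsilon Q^{O(1)},\qquad k\in K.
\end{equation}
The implied constants are independent of $F$.
\end{theorem}

\subsection{Outline of the method}

When one of $\pi_2,\pi_3$ is induced, Theorem \ref{thm:local} reduces to the near constancy of a pairing of Whittaker functions under lower triangular translates of size $1/Q$. This mechanism is due to \cite{HMN22, Ye25}, where it is verified by explicit computation with newvectors. We derive it from the local functional equation for $\GL_2\times\GL_2$ at finite places, and from the Casimir equation at infinite places. Functional equations were used in a related way in \cite{MV10, JN19}. When $\pi_2$ and $\pi_3$ are both square-integrable, the integral over all of $G$ is known exactly, and we locate its mass. For earlier uses of averaged test vectors, see \cite{BR10, NV21}.

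The global argument starts from the Cauchy--Schwarz inequality and the amplifier of \cite{Ve10, MV10}. The average in \eqref{eq:local} lets us smooth $|\varphi_2|^2$ and $|\varphi_3|^2$ separately, after which they satisfy good pointwise bounds. The spectral gap of a ball average then finishes the proof. No L-function or local integral on the dual side has to be estimated, and this accounts for the exponent. It agrees with the one that Blomer and Khan \cite{BK19} obtain for $L(\pi,\frac12)^4$ in the level aspect. As in \cite{HY26}, Rankin--Selberg bounds replace the Ramanujan conjecture in the main term.

\section{Preliminaries}

\subsection{Notations and measure normalization}\label{sec:notation}

Let $F$ be a local field of characteristic zero with normalized absolute value $|\cdot|_F$. If $F$ is non-archimedean, then $\oo,\p,\varpi,q$ have their usual meanings, $\psi$ is an additive character of conductor $\oo$, and $c(\cdot)$ is the conductor exponent. If $F$ is archimedean, then $d=[F:\mathbb R]$, $|\cdot|_F=|\cdot|^d$ and $\psi(x)=e^{2\pi i\mathrm{Tr}(x)}$. We write
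$$n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad n'(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.$$

For split $D$, let $K$ be the standard maximal compact subgroup, and put $\|g\|=|y|_F$ for $g\in Ka(y)K$ with $|y|_F\ge1$. For non-split $D$, put $\|g\|=1$. At finite places we normalize $\mathrm{vol}(K)=1$ in the split case and $\mathrm{vol}(G)=2/(q-1)$ otherwise. With these measures the Jacquet--Langlands correspondence preserves formal degrees. At infinite places we fix any Haar measures. In the coordinates $g=n(u)a(y)n'(x)$ we have $dg\asymp|y|_F^{-1}du\,d^\times y\,dx$.

The value of $\epsilon>0$ may change from line to line.

\subsection{Representations of $\GL_2(F)$}

We identify a vector with its Whittaker function $W$, and write $W(y)=W(a(y))$ for its Kirillov function. The norm is that of $L^2(F^\times,d^\times y)$. If $\pi$ is square-integrable, its formal degree satisfies $d(\pi)\ll C(\pi\otimes\tilde\pi)^{1/2}$; see \cite{Car84} for the non-archimedean case.

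Theorem \ref{thm:local} is symmetric in $\pi_2$ and $\pi_3$. It is also unaffected by twisting the $\pi_i$ by unitary characters with product $1$. We use this to normalize $\pi_2$ and $\pi_3$ as follows.

\subsubsection{Archimedean fields}

We twist so that each $\omega_i$ has bounded conductor. Let $\sX,\sH,\sY$ be the derivatives at $x=0$ of $n(x)$, $\mathrm{diag}(e^{x/2},e^{-x/2})$ and $n'(x)$. For $F=\mathbb C$ we take holomorphic derivatives. The Casimir element $\sX\sY+(\sH-\frac12)^2$ acts on $\pi_i$ by a scalar $\nu_i^2$. Hence, in the Kirillov model,
\begin{equation}\label{eq:Kir}
\sX=2\pi iy,\qquad\sH=y\partial_y-\kappa_i,\qquad\sY=(2\pi iy)^{-1}\left(\nu_i^2-(\sH-\tfrac12)^2\right),
\end{equation}
where $\kappa_i=O(1)$ is a constant. For $F=\mathbb C$ the antiholomorphic derivatives obey the same formulas, with $\bar y$ and $\bar\nu_i^2$. Put
$$t_i=1+|\nu_i|,\qquad R=\max\Big\{t_2t_3,\ \prod_{\pm,\pm}(1+|\nu_1\pm\nu_2\pm\nu_3|)^{1/2}\Big\},$$
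so that $T_i\asymp t_i^d$ and $Q\asymp R^d$. The identity $\prod(\nu_1\pm\nu_2\pm\nu_3)=(\nu_1^2-\nu_2^2-\nu_3^2)^2-4\nu_2^2\nu_3^2$ gives
\begin{equation}\label{eq:Heron}
\nu_1^2-\nu_2^2-\nu_3^2\ll R.
\end{equation}

\subsubsection{Non-archimedean fields}

We twist so that $\pi_2$ and $\pi_3$ have minimal conductor among their twists. For $i=2,3$ write $c_i=c(\pi_i)$ and $T_i=q^{n_i}$. There are four possibilities; see \cite{BH06, BHK98}.
\begin{itemize}
\item $\pi_i$ is unramified, and $n_i=0$.
\item $\pi_i$ is induced from a ramified and an unramified unitary character, and $c_i=c(\omega_i)=n_i$.
\item $\pi_i$ is an unramified twist of the Steinberg representation, and $c_i=n_i=1$.
\item $\pi_i$ is supercuspidal, $n_i=\lceil c_i/2\rceil$ and $c(\omega_i)\le c_i/2$. Moreover $c(\pi_i\otimes\mu)=c_i$ whenever $c(\mu)\le c_i/2$.
\end{itemize}

\begin{lemma}\label{lem:cond}
Write $c=c(\pi_1\otimes\pi_2)$.
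\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Suppose that $\omega_3$ is unramified. Then $c$ is even and $c\ge2n_2$. If $c=2n_2$ and $\pi_2$ is not supercuspidal, then $c(\pi_1)\le n_2$.
\item In general, and without any normalization by twists, $2n_2\le c+3c(\omega_3)$.
\item If $\pi_2,\pi_3$ are supercuspidal, $n_2\ge n_3$ and $c(\chi)\le n_3$, then $C(\pi_1\otimes\pi_2\otimes\chi)\le Q^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the Langlands parameter of $\pi_i$. For $u>0$ let $P_u$ be the ramification group of upper index $u-1$, so that $P_u$ is the inertia group for $u\le1$. A parameter $V$ has conductor exponent at least $\int_0^\infty\operatorname{codim}V^{P_u}\,du$, with equality if the monodromy vanishes on $V^{P_1}$. Put
$$\alpha(u)=\operatorname{codim}(\sigma_2\otimes\tilde\sigma_2)^{P_u},\qquad\beta(u)=\operatorname{codim}(\sigma_1\otimes\sigma_2)^{P_u}.$$
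The function $\alpha$ is non-increasing with values in $\{0,2,3\}$, and $\int\alpha=2n_2$ unless $\pi_2$ is special.

For $u>c(\omega_3)$, the restrictions of $\sigma_1$ and $\tilde\sigma_2$ to $P_u$ are semisimple and have the same determinant. If they share a constituent, they are therefore isomorphic. Hence $\beta(u)\in\{\alpha(u),4\}$ for such $u$.

(1) If $\pi_2$ is not special, then $c\ge\int\alpha=2n_2$. Suppose that $\pi_2$ is not supercuspidal. If $\beta(1)=4$, then $c\ge2n_2+2$. Otherwise $\sigma_1\cong\tilde\sigma_2$ on inertia, so $c(\pi_1)\le n_2$, and $c=2$ if $\pi_2$ is special.

On inertia, $\sigma_1\otimes\sigma_2$ is orthogonal with trivial determinant. So $\int\beta$ is even by Serre's theorem \cite{Ser71}. The monodromy contributes only when both $\sigma_i$ are scalar on inertia, and it then contributes $0$ or $2$.

(2) If $\pi_2$ is not special, then $c\ge\int_{c(\omega_3)}^\infty\alpha\ge2n_2-3c(\omega_3)$. If $\pi_2$ is special, the claim is trivial for ramified $\omega_3$, and follows from (1) otherwise.

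(3) For $u>n_3$, both $\chi$ and $\sigma_3$ are trivial on $P_u$. Thus $c(\pi_1\otimes\pi_2\otimes\chi)\le4n_3+\int_{n_3}^\infty\beta$. If $\beta(u)=4$ for some $u>n_3$, the right side equals $\frac12c(\pi_1\otimes\pi_2\otimes\pi_3)$. Otherwise $\beta=\alpha$ on $(n_3,\infty)$. Either $\alpha$ vanishes there, or $\alpha\ge2$ on $(0,n_3]$. In both cases $\int_{n_3}^\infty\alpha\le2n_2-2n_3$, and the right side is at most $2n_2+2n_3$.
\end{proof}

\subsection{The local trilinear forms}

Invariant trilinear forms are unique up to scalars \cite{Pra90, Lok01}. Hence $|I^T|=|\ell|^2$ for one such form $\ell$, and $\J(\varphi_2,\varphi_3)$ is the squared norm of the functional $\ell(\cdot,\varphi_2,\varphi_3)$. In particular $\J(\varphi_2,g\varphi_3)=\J(g^{-1}\varphi_2,\varphi_3)$. We assume from now on that $\ell\ne0$.

Let $\mathcal I(\chi_1,\chi_2)$ be the normalized induction, where $|\chi_1|=|\chi_2|^{-1}=|\cdot|_F^\theta$. For a section $f$ write $f(x)=f(n'(x))$. Every function in $C_c^\infty(F)$ arises in this way, and
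\begin{equation}\label{eq:action}
(n(u)f)(x)=\frac{\chi_1^{-1}\chi_2(1+xu)}{|1+xu|_F}f\Big(\frac x{1+xu}\Big),\qquad(a(y)f)(x)=\chi_1(y)|y|_F^{1/2}f(xy).
\end{equation}
We use this model in two situations:
\begin{itemize}
\item $\pi_3=\mathcal I(\chi_1,\chi_2)$ with $0\le\theta\le\vartheta$;
\item $F$ is non-archimedean, $\theta=-\frac12$, $\pi_3$ is the special quotient of $\mathcal I(\chi_1,\chi_2)$, and $\pi_2$ is square-integrable.
\end{itemize}
In both, the invariant norm is $\|f\|^2=\int_F|\hat f(\xi)|^2|\xi|_F^{-2\theta}d\xi$. For $W_1\in\mathcal W(\pi_1,\bar\psi)$, $W_2\in\mathcal W(\pi_2,\psi)$ and a character $\chi$, put
$$\mathcal F_\chi(W_1,W_2;x)=\int_{F^\times}W_1(a(y)n'(x))W_2(a(y)n'(x))\chi(y)|y|_F^{-1/2}d^\times y.$$

\begin{lemma}\label{lem:RS}
In both situations, with absolute implied constants,
$$|I^T(W_1,W_2,f)|\asymp|\gamma(\pi_1\otimes\pi_2\otimes\chi_1,\tfrac12)|\cdot\Big|\int_Ff(x)\mathcal F_{\chi_1}(W_1,W_2;x)\,dx\Big|^2.$$
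\end{lemma}

\begin{proof}
The integral on the right is the local Rankin--Selberg integral. By \cite[Lemma 3.4.2]{MV10}, $I^T$ is the product of this integral and the one for the dual data, up to measure constants. The identity continues analytically in the inducing characters as long as both sides converge absolutely. The local functional equation then gives the stated form; see \cite[Lemmas 5 and 6]{BJN23} and \cite{Hsi21}.

In the first situation both sides converge because $3\vartheta<\frac12$. In the second, matrix coefficients of $\pi_2$ are $O(\|g\|^{-1})$ and its Kirillov functions are $O(|y|_F)$. So both sides converge in a neighbourhood of $|\theta|\le\frac12$, and we let $\theta\to-\frac12$ through the complementary series.
\end{proof}

\begin{lemma}\label{lem:HS}
Suppose that $\pi_2,\pi_3$ are square-integrable. Let $\varphi_2,\varphi_3$ be unit vectors, and let $\mathcal B(\pi_2)$ be an orthonormal basis of smooth vectors. Then
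$$\sum_{\varphi\in\mathcal B(\pi_2)}\J(\varphi,\varphi_3)=\frac1{d(\pi_3)},\qquad\int_G\J(\varphi_2,g\varphi_3)\,dg=\frac1{d(\pi_2)d(\pi_3)}.$$
\end{lemma}

\begin{proof}
Since $\pi_2$ is square-integrable, the Hilbert tensor product $\Pi=\pi_1\otimes\pi_2$ embeds in a multiple of the regular representation. By Schur orthogonality, $d(\pi_3)\int_G\langle g\varphi_3,\varphi_3\rangle\Pi(g)\,dg$ is the orthogonal projection onto the span of the images of $\bar\varphi_3$ under the embeddings $\bar\pi_3\to\Pi$. This projection is non-zero because $\ell\ne0$, and it has rank one by the uniqueness of $\ell$. Its trace gives the first formula. The second follows by Schur orthogonality for $\pi_2$.
\end{proof}

For non-split $D$, this proves Theorem \ref{thm:local} with $H=1$.

\section{Construction of test vectors}

In this section $G=\mathrm{PGL}_2(F)$. The field is non-archimedean in \S\S3.1--3.3 and archimedean in \S\S3.4--3.5. Every vector constructed below is fixed by a principal congruence subgroup of level $Q^{O(1)}$, or has Sobolev norms $\ll_\epsilon Q^{O(1)}$. This gives \eqref{eq:moderate}, so we concentrate on \eqref{eq:local}.

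\subsection{Translated Whittaker functions}

Put $K_j=a(\varpi^{-j})Ka(\varpi^j)$. This group contains $n(\p^{-j})$ and $n'(\p^j)$. We call $W\in\pi_2$ \emph{$m$-stable} if the Kirillov function of $n'(x)W$ is supported on $\oo^\times$ for every $x\in\p^m$.

\begin{proposition}\label{prop:const}
Let $W_2$ be $m$-stable, let $W_1$ be arbitrary, and let $\chi$ be a character. Put $b=\max\{1,c(\omega_1\omega_2\chi^2)\}$ and $c=c(\pi_1\otimes\pi_2\otimes\chi)$. Then $\mathcal F_\chi(W_1,W_2;x)$ is constant on $\p^e$ for every integer $e\ge\max\{\lfloor c/2\rfloor,m+b-1\}$.
\end{proposition}

\begin{proof}
Only $\chi|_{\oo^\times}$ matters, so we take $\chi$ unitary and absorb it into $\pi_1$. It suffices to show that
$$\widehat{\mathcal F}(\xi)=\int_{\p^m}\mathcal F(x)\psi(\xi x)\,dx$$
vanishes when $|\xi|_F=q^r$ with $r>e$. For a Schwartz function $\Phi$ on $F^2$, the functional equation \cite{Jac72} reads
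$$\gamma(\pi_1\otimes\pi_2,s)\int W_1W_2(g)\Phi(e_2g)|\det g|_F^sdg=\pm\int W_1W_2(g)\hat\Phi(e_2g)\frac{|\det g|_F^{1-s}}{\omega_1\omega_2(\det g)}dg.$$
Here $\hat\Phi(u',z')=\iint\Phi(u,z)\psi(uz'-zu')\,du\,dz$. The integrals run over $g=z\,a(y)n'(x)$, for which $e_2g=(zx,z)$. We take
$$\Phi(u,z)=1_{\p^m}(u)\,\psi(\xi u)\,1_{1+\p^{r-m}}(z).$$

On the left, $x\in\p^m$ and hence $y\in\oo^\times$. Since $r-m\ge b$, the integral is a non-zero multiple of $\widehat{\mathcal F}(\xi)$, independent of $s$.

On the right, $\hat\Phi$ is supported on $u'\in\p^{m-r}$ and $z'\in-\xi+\p^{-m}$. So $|z|_F=q^r$, and again $x\in\p^m$ and $y\in\oo^\times$. The integral is thus a constant multiple of $q^{-2rs}$.

If $\widehat{\mathcal F}(\xi)\ne0$, then $\gamma(\pi_1\otimes\pi_2,s)$ is a multiple of $q^{-2rs}$. The two L-factors in $\gamma$ have their poles on opposite sides of $\Re s=\frac12$, so both must be trivial. Therefore $c=2r$, which contradicts $r>\lfloor c/2\rfloor$.
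\end{proof}

For supercuspidal $\pi_i$, let $V_i$ be the span of the Kirillov functions $\mu1_{\oo^\times}$ with $c(\mu)\le c_i/2$. This space is stable under $a(\oo^\times)$ and $n(\p^{-\lfloor c_i/2\rfloor})$. It is also stable under $w_i=\left(\begin{smallmatrix}0&1\\ \varpi^{c_i}&0\end{smallmatrix}\right)$. Indeed $c(\pi_i\otimes\mu^{-1})=c_i$, so the functional equation for $\GL_2\times\GL_1$ shows that $w_i$ maps $\mu1_{\oo^\times}$ to a multiple of $\omega_i\mu^{-1}1_{\oo^\times}$. Conjugating by $w_i$, we obtain:
\begin{equation}\label{eq:Vi}
V_i\text{ is stable under }n'(\p^{n_i}),\text{ fixed by }n'(\p^{c_i}),\text{ and killed by averaging over }n'(\p^{c_i-1}).
\end{equation}

\begin{lemma}\label{lem:window}
Let $\pi_2$ be ramified and $n=n_2$. Put $m=n$ if $\pi_2$ is supercuspidal, and $m=n+1$ otherwise. There are a unit vector $W$ and a set $E_2\subset\p^n$ of measure $\gg q^{-n}$ with the following property. For $x_0\in E_2$, the vector $W'$ with Kirillov function $1_{\oo^\times}\cdot n'(x_0)W$ is $m$-stable and has norm $\gg1$. In the supercuspidal case $W'=n'(x_0)W$.
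\end{lemma}

\begin{proof}
In the supercuspidal case take $W\in V_2$ and $E_2=\p^n$.

Otherwise, let $K_n(i)$ denote the principal congruence subgroups of $K_n$, taken in $\GL_2(F)$. Let $V$ be the space of vectors fixed by $K_n(n)$. Their Kirillov functions are supported on $\oo$. Let $V'$ consist of those supported on $\oo^\times$. It is the orthogonal complement in $V$ of the vectors fixed by $n(\p^{-1})$. It is non-zero, because the newvector lies in $V$ and does not vanish at $1$.

The groups $n'(\p^{n+1})\subset K_n(1)$ and $n(\p^{-1})\subset K_n(n-1)$ commute modulo $K_n(n)$. So every vector of $V'$ is $(n+1)$-stable.

Three suitable conjugates of $n(\p^{-1})$ generate a normal subgroup of $K_n/K_n(n)$, namely $\mathrm{SL}_2(\oo/\p)$ if $n=1$ and $\mathfrak{sl}_2(\oo/\p)$ if $n\ge2$. The sum $V_0\supset V'$ of the three corresponding translates of $V'$ is therefore $K_n$-stable, and $\dim V_0\le3\dim V'$. For each $x_0\in\p^n$, the mean of $\|W'\|^2$ over an orthonormal basis of $V_0$ is thus at least $\frac13$. Hence, for some basis vector $W$, we have $\|W'\|^2\ge\frac16$ on at least a sixth of $\p^n$.
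\end{proof}

\subsection{The case of an induced representation}

Suppose that $\pi_2,\pi_3$ are not both supercuspidal. After exchanging them if necessary, one of the following holds:
\begin{enumerate}[label=(\Alph*)]
\item $\pi_3$ is unramified, and $0\le\theta\le\vartheta$;
\item $\pi_3$ is a ramified principal series, $\pi_2$ is ramified, and $\theta=0$;
\item $\pi_3$ is special, $\pi_2$ is square-integrable, and $\theta=-\frac12$.
\end{enumerate}
Let $c=c(\pi_1\otimes\pi_2\otimes\chi_1)$. In each case $c(\pi_1\otimes\pi_2\otimes\pi_3)\ge2c$. Put
$$e=c/2\ \text{ in cases (A) and (C)},\qquad e=\max\{\lfloor c/2\rfloor,n_2+n_3\}\ \text{ in case (B)}.$$
By Lemma \ref{lem:cond}(1), $e$ is an integer with $q^{n_2}\le q^e\le Q$. If $e=0$, all three representations are unramified. Then $I^T\asymp1$ for spherical vectors \cite{Ich08}, and we take $H=1$. We assume $e\ge1$ from now on.

\subsubsection{The gamma factor}

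We claim that $|\gamma(\pi_1\otimes\pi_2\otimes\chi_1,\frac12)|\gg q^{-2e\theta}$. The $\varepsilon$-factor has exactly this modulus. In cases (A) and (B) the L-factors are $\asymp1$.

In case (C) we need $L(\pi_1\otimes\pi_2\otimes\chi,0)\ll1$, where $\chi=\chi_1|\cdot|_F^{1/2}$ satisfies $\omega_1\omega_2\chi^2=1$. The inverse roots of this L-factor either have modulus at most $q^{-1/2+\vartheta}$, or come from an unramified twist carrying $\tilde\pi_2$ to $\pi_1\otimes\chi$. The latter are $\pm1$, by comparison of central characters. A root $+1$ would make $\gamma$ vanish, and then $I^T=0$ by Lemma \ref{lem:RS}. This is excluded, so the claim holds.

Let $f$ be the unit vector proportional to $1_{\p^e}$. Since $\|1_{\p^e}\|^2\asymp q^{-e(1+2\theta)}$, Lemma \ref{lem:RS} gives
\begin{equation}\label{eq:Ilower}
|I^T(W_1,W_2,f)|\gg q^{-e}|\mathcal F_{\chi_1}(W_1,W_2;0)|^2\quad\text{if $\mathcal F_{\chi_1}$ is constant on $\p^e$}.
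\end{equation}
Put $b=\max\{1,n_3\}$. By \eqref{eq:action}, $f$ is fixed by $n(\p^{b-e})$ and is an eigenvector of $a(\oo^\times)$.

\subsubsection{A pointwise lower bound}

We now find a unit vector $W\in\pi_2$ and a set $E_2\subset\p^{n_2}$ of measure $\gg q^{-n_2}$ such that
\begin{equation}\label{eq:pointwise}
\J(n'(x_0)W,f)\gg q^{-e},\qquad x_0\in E_2.
\end{equation}

Suppose first that $\pi_2$ is unramified, or that $e=n_2$ and $\pi_2$ is not supercuspidal. Then we are in case (A) or (C), so $\chi_1$ is unramified. Also $c(\pi_2)=n_2\le e$ and $c(\pi_1)\le e$, by Lemma \ref{lem:cond}(1) when $\pi_2$ is ramified. Take $W_1,W$ to be the unit newvectors and $E_2=\p^{n_2}$. Both vectors are fixed by $n'(\p^e)$, so $\mathcal F_{\chi_1}$ is constant on $\p^e$. One of $\pi_1,\pi_2$ is ramified, and has an L-factor of degree at most one. Summing the series, we find
$$|\mathcal F_{\chi_1}(W_1,W;0)|\asymp|(1-z_1)(1-z_2)|^{-1}$$
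with $|z_1|,|z_2|<1$. This is $\gg1$, and \eqref{eq:pointwise} follows from \eqref{eq:Ilower}.

In all other cases take $W,E_2,W',m$ from Lemma \ref{lem:window}. Then $e\ge m+b-1$. Let $W_1$ have Kirillov function $\overline{\chi_1W'}$. By Proposition \ref{prop:const}, $\mathcal F_{\chi_1}(W_1,W';x)=\|W'\|^2$ on $\p^e$, so $|\ell(W_1,W',f)|^2\gg q^{-e}$.

It remains to see that $W''=n'(x_0)W-W'$ satisfies $\ell(W_1,W'',f)=0$. If $W''\ne0$, then $m=n_2+1\ge2$ and $e\ge b+1$. So $n(\p^{-1})$ fixes both $f$ and $W''$, while averaging over it kills $W_1$. This proves \eqref{eq:pointwise}.

\subsubsection{Integration}

In cases (B) and (C) we have $b=n_3$. The set $E=n(\p^{n_3-e})a(\oo^\times)n'(E_2)$ has volume $\gg q^{e-n_2-n_3}$, and $\J(gW,f)\gg q^{-e}$ on it. Thus
$$\int_E\J(gW,f)\,dg\gg\frac1{T_2T_3}.$$
Put $j=\max\{e-n_3,n_2\}$. Then $E\subset K_jK_{n_2}$, so $a(\varpi^j)Ea(\varpi^{-n_2})\subset Ka(\varpi^{j-n_2})K$. Hence \eqref{eq:local} holds with $\varphi_2=a(\varpi^{n_2})W$, $\varphi_3=a(\varpi^j)f$ and $H=q^{j-n_2}\le Q/T_2T_3$.

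In case (A) we first pass to spherical vectors. Put $\alpha=\chi_1\chi_2^{-1}(\varpi)/q$, so that $|\alpha|=q^{-1-2\theta}$. The section $s_j(x)=\alpha^{\max\{0,j-\mathrm{ord}(x)\}}$ is fixed by $K_j$, and
$$\|s_j\|^2\asymp q^{-j(1+2\theta)},\qquad s_e-\alpha s_{e-1}=(1-\alpha)1_{\p^e}.$$
With $f_j=s_j/\|s_j\|$, this gives $f=O(1)f_e+O(q^{-1/2})f_{e-1}$. By \eqref{eq:pointwise} there is $j\in\{e-1,e\}$ such that $\J(n'(x_0)W,f_j)\gg q^{-j}$ on half of $E_2$.

If $j\ge n_2$, we argue as above, with $f_j$ and $n(\p^{-j})$ in place of $f$ and $n(\p^{n_3-e})$. If $j=n_2-1$, we fix one such $x_0$ and take $\varphi_2=a(\varpi^j)n'(x_0)W$, $\varphi_3=a(\varpi^j)f_j$ and $H=1$. Then $\varphi_3$ is spherical, so the integrand in \eqref{eq:local} is constant and $\gg q^{-n_2}$.

\subsection{The case of two supercuspidal representations}

We may assume $n_2\ge n_3$. Put $e=\lfloor\log_qQ\rfloor\ge n_2+n_3$.

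\begin{lemma}\label{lem:vanish}
If $r+c_3>e$, then $\ell(W_1,W_2,W_3)=0$ for all $W_1\in\pi_1$, $W_2\in V_2$ and $W_3\in a(\varpi^{-r})V_3$.
\end{lemma}

\begin{proof}
The hypothesis implies $r\ge1$ and $2r+c_3-1\ge c_2$. The function $W_3$ is supported on $\varpi^r\oo^\times$. So $W_2\otimes W_3$ is fixed by $n(\oo)$ and killed by averaging over $n(\p^{-1})$. Consequently $\ell(W_1,W_2,W_3)$ depends only on $W_1|_{\oo^\times}$.

Regard $\ell$ as a distribution on $(F^\times)^3$. It is supported on $y_1=y_2+y_3$ by invariance under $n(F)$, and it is invariant under dilations. Hence it is obtained by applying a fixed distribution to the function
$$z\longmapsto\ell_z(W_1,W_2,W_3)=\int_{F^\times}W_1((1+z)y)W_2(y)W_3(zy)\,d^\times y,\qquad z\in\varpi^r\oo^\times.$$

Let $x\in\p^{r+c_3-1}\subset\p^e$ and $x'=x/(1+z)$. Then $a(1+z)n'(x)=n'(x')a(1+z)$. Also $x-x'\in\p^{c_2}$, so $n'(x)W_2=n'(x')W_2\in V_2$ by \eqref{eq:Vi}. Expand $W_3(zy)=\sum_\chi t_\chi\chi(y)$ on $\oo^\times$, where $c(\chi)\le n_3$. We get
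$$\ell_z(n'(x)W_1,n'(x)W_2,W_3)=\sum_\chi t_\chi\,\mathcal F_\chi(a(1+z)W_1,W_2;x').$$
By Lemma \ref{lem:cond}(3) and Proposition \ref{prop:const}, with $m=n_2$ and $b\le n_3$, this does not depend on $x$. By invariance, $\ell(W_1,W_2,n'(-x)W_3)$ does not depend on $x$ either. Its average over $x\in\p^{r+c_3-1}$ vanishes by \eqref{eq:Vi}.
\end{proof}

Let $o_j$ be the vertex of the Bruhat--Tits tree fixed by $K_j$, and let $o_{j+1/2}$ be the midpoint between $o_j$ and $o_{j+1}$. The stabilizer $\mathcal K_i$ of $x_i=o_{c_i/2}$ in $G$ is generated by $a(\oo^\times)$, $n(\p^{-\lfloor c_i/2\rfloor})$ and $w_i$. So it preserves $V_i$.

Let $\Theta(g)$ be the mean of $\J(W_2,gW_3)$ over orthonormal bases of $V_2$ and $V_3$. It is left $\mathcal K_2$-invariant and right $\mathcal K_3$-invariant. By Lemma \ref{lem:HS}, $\int_G\Theta\gg1/T_2T_3$.

Every $g$ lies in $\mathcal K_2a(\varpi^{-r})\mathcal K_3$, where $r+(c_3-c_2)/2=\mathrm{dist}(x_2,gx_3)$. By Lemma \ref{lem:vanish}, $\Theta(g)\ne0$ forces
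$$\mathrm{dist}(x_2,gx_3)\le e-\tfrac12(c_2+c_3).$$
If $c_i$ is odd, half of $\mathcal K_i$ exchanges the two vertices next to $x_i$. Passing to the nearer of them shortens a non-zero distance by $\frac12=n_i-\frac{c_i}2$. Therefore at least a quarter of the mass of $\Theta$ lies where $\mathrm{dist}(o_{n_2},go_{n_3})\le e-n_2-n_3$. For some pair of basis vectors, \eqref{eq:local} then holds with $\varphi_i=a(\varpi^{n_i})W_i$ and $H=q^{e-n_2-n_3}$.

\subsection{Archimedean principal series}

Let $F$ be archimedean and $\pi_3=\mathcal I(\chi_1,\chi_2)$ with $0\le\theta\le\vartheta$. Put
$$\eta=c_0R^{-\epsilon},\qquad\rho=\eta^2/R,$$
where $c_0>0$ will be small in terms of $\epsilon$. The constants in \eqref{eq:loc} and Proposition \ref{prop:arch} do not depend on $c_0$. Fix a non-zero smooth function $h\ge0$ supported on $|x|\le1$. Let $W\in\pi_2$ be the unit vector proportional to $h((y-1)/\eta)$, and write $W_x=n'(x)W$.

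By \eqref{eq:Kir}, any fixed word in $(\sX-2\pi i)/\eta$, $\eta\sH$ and $\eta^2t_2^{-2}\sY$ maps $W$ to a vector of norm $O(1)$. Moreover
$$n'(-x)\sX n'(x)=\sX+2x\sH-x^2\sY,\qquad n'(-x)\sH n'(x)=\sH-x\sY.$$
Hence, for $|x|\le3\eta^2/t_2$ and every $N$,
\begin{equation}\label{eq:loc}
\|(y-1)^NW_x\|\ll_N\eta^N,\qquad\|\sH W_x\|\ll t_2/\eta.
\end{equation}

\begin{proposition}\label{prop:arch}
For each $|x_0|\le\eta^2/t_2$ there is $W_1\in\pi_1$ of norm at most $1$ such that $\mathcal F_{\chi_1}(W_1,W_{x_0};x)=1+O_\epsilon(\eta)$ for $|x|\le2\rho$.
\end{proposition}

\begin{proof}
Fix a smooth cutoff $0\le\phi\le1$, equal to $1$ on $|y-1|\le\frac14$ and supported on $|y-1|\le\frac12$. Let $U$ be multiplication by $\chi_1/|\chi_1|$, viewed as an isometry from the $\psi$-Kirillov model of $\pi_2$ to that of $\bar\pi_1$. Then $U^{-1}\sH U=\sH+\tau$ with $\tau=\pm\nu_3+O(1)$. On compactly supported functions, \eqref{eq:Kir} gives
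$$\sY-U^{-1}\sY U=(2\pi iy)^{-1}\left(\nu_2^2-\nu_1^2+\tau^2+\tau(2\sH-1)\right).$$
Here $\nu_2^2-\nu_1^2+\tau^2\ll R$ by \eqref{eq:Heron}.

Put $\Xi(x)=n'(-x)U(\phi W_x)\in\bar\pi_1$. Then
$$\partial_x\Xi(x)=n'(-x)U\left([\phi,\sY]+(\sY-U^{-1}\sY U)\phi\right)W_x.$$
The commutator $[\phi,\sY]$ has order one in $\sH$ and bounded coefficients. So \eqref{eq:loc} yields
$$\|\partial_x\Xi(x)\|\ll R+t_2t_3/\eta\ll R/\eta.$$
For $F=\mathbb C$ the same holds for $\partial_{\bar x}$.

Let $W_1$ be the complex conjugate of $U(\phi W_{x_0})$, and let $|x|\le2\rho$. The vector $V_x=n'(x)\overline{W_1}$ equals $n'(x_0+x)\Xi(x_0)$. It therefore differs from $n'(x_0+x)\Xi(x_0+x)=U(\phi W_{x_0+x})$ by $O(\rho R/\eta)=O(\eta)$ in norm. We have
$$\mathcal F_{\chi_1}(W_1,W_{x_0};x)=\int_{F^\times}(UW_{x_0+x})(y)\,\overline{V_x(y)}\,|y|_F^{\theta-1/2}d^\times y,$$
and we insert $1=\phi+(1-\phi)$. By \eqref{eq:loc}, the term with $\phi$ is
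$$\int\phi^2|W_{x_0+x}|^2|y|_F^{\theta-1/2}d^\times y+O(\eta)=1+O(\eta).$$

In the term with $1-\phi$, the range $|y|_F\ge Y$ contributes $O_N(Y^{-1/2}\eta^N)$ for $Y\le1$, again by \eqref{eq:loc}. For $|y|_F\le Y$ we use \cite[Proposition 3.2.3]{MV10}: a Kirillov function is bounded by $|y|_F^{1/2-\vartheta-\epsilon}$ times a fixed Sobolev norm, uniformly in the representation. That range thus contributes $O((R/\eta)^AY^{1/4})$ for a constant $A$. Take $Y=(\eta/R)^{4A+4}$. Since $R/\eta\le\eta^{-1-1/\epsilon}$, both contributions are $O_\epsilon(\eta)$ once $N$ is large.
\end{proof}

Let $f(x)=h(x/\rho)$, so that $\|f\|^2\asymp\rho^{d(1+2\theta)}$. Put $Z=\eta/(\rho t_3)\ge t_2$ and
$$E=\left\{n(u)a(y)n'(x_0):\ |u|\le Z,\ |y-1|\le\tfrac14,\ |x_0|\le\eta^2/t_2\right\}.$$
For such $u,y$, formula \eqref{eq:action} shows that $a(y)^{-1}n(-u)f$ is supported on $|x|\le2\rho$. Up to a constant of modulus one and a factor $1+O(\eta)$, it is a non-negative function with integral $\asymp\rho^d$. By Stirling's formula, the gamma factor in Lemma \ref{lem:RS} is $\gg Q^{-2\theta}\gg\rho^{2d\theta}$. For small $c_0$, Proposition \ref{prop:arch} therefore gives
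$$\J(gW,f/\|f\|)\gg\rho^d,\qquad g\in E.$$

Now $\rho^d\,\mathrm{vol}(E)\asymp\eta^{3d}/T_2T_3$. On $a(Z)^{-1}Ea(t_2)$ we have $\|g\|\ll(Z/t_2)^d\asymp\eta^{-d}Q/T_2T_3$. So \eqref{eq:local} holds with $\varphi_2=a(t_2)^{-1}W$ and $\varphi_3=a(Z)^{-1}f/\|f\|$.

\subsection{The case of two discrete series}

Let $F=\mathbb R$, and let $\pi_2,\pi_3$ be discrete series of weights $k_2\ge k_3\ge2$. In each $\pi_i$ let $e_n$ be a unit vector of weight $n$. The lowering operator, suitably normalized, satisfies $\|\mathsf Le_{n+2}\|^2=(n+1)^2-4\nu_i^2$. We take $\varphi_2=e_{k_2}$ and $\varphi_3=e_{k_3}$, and put $p_n=|\ell(e_{-n-k_3},e_n,\varphi_3)|^2$. By weight considerations and Lemma \ref{lem:HS},
\begin{equation}\label{eq:pn}
\J(g\varphi_2,\varphi_3)=\sum_np_n|\langle g\varphi_2,e_n\rangle|^2,\qquad\sum_np_n=\frac1{d(\pi_3)}.
\end{equation}

Since $\mathsf L\varphi_3=0$, the invariance of $\ell$ under $\mathsf L$ gives
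$$\left((n+k_3+1)^2-4\nu_1^2\right)p_{n+2}=\left((n+1)^2-4\nu_2^2\right)p_n.$$
By \eqref{eq:Heron}, $\nu_1^2-\nu_2^2\ll R$. Let $N_0=BR/k_3\gg Bk_2$, where $B$ is a large constant. For $|n|\ge N_0$ we get
$$p_{n+2}=\Big(1-\frac{2k_3}n\big(1+O(B^{-1})\big)\Big)p_n.$$
As $k_3\ge2$, the sequence $|n|^{5/4}p_n$ is non-increasing in $|n|$ on each side of this range. Hence
$$\sum_{|n|>B'N_0}p_n\ll B'^{-1/4}\sum_{N_0\le|n|\le2N_0}p_n,\qquad B'\ge2.$$
So half of $\sum p_n$ comes from $|n|\ll R/k_3$.

Let $n=\pm(k_2+2j)$ and $z=4/(\|g\|+2+\|g\|^{-1})$. On the component of $G$ where $\pm\det g>0$, the classical formula for matrix coefficients reads
$$|\langle g\varphi_2,e_n\rangle|^2=\binom{k_2+j-1}jz^{k_2}(1-z)^j,$$
and Haar measure is proportional to $z^{-2}dz$. Under the probability measure $d(\pi_2)|\langle g\varphi_2,e_n\rangle|^2dg$, the variable $z$ thus has the beta distribution with parameters $(k_2-1,j+1)$. Its mean is $\mu=(k_2-1)/(k_2+j)$, and its second moment is at most $2\mu^2$. By the Paley--Zygmund inequality, $z\ge\mu/2$ with probability at least $\frac18$, and then $\|g\|\le16|n|/k_2$.

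Inserting this in \eqref{eq:pn} gives \eqref{eq:local} with $H\asymp R/k_2k_3$. This completes the proof of Theorem \ref{thm:local}.

\section{Application to subconvexity problems}

We return to the notation of Theorem \ref{thm:main}. We write $\mathcal L$ for the central value and assume $\mathcal L\ne0$. Implied constants may depend on $\mathbb F$ and $\epsilon$.

\subsection{Triple product period formula}

Let $S$ consist of the infinite places, the places dividing the discriminant of $\mathbb F$, and the finite places with $Q_v>1$. At the latter $Q_v\ge q_v^{1/4}$, so $A^{|S|}\ll Q^\epsilon$ for any constant $A$. We may therefore multiply local estimates over $S$.

For $v\notin S$, choose unitary characters $\mu_{i,v}$ with product $1$ such that each $\pi_{i,v}\otimes\mu_{i,v}$ is unramified with trivial central character. We twist the action of $\GL_2(\mathbb F_v)$ on $\pi_i$ by $\mu_{i,v}$, and the action on products of forms accordingly. Spherical vectors, Hecke eigenvalues $\lambda_i(\mathfrak n)$ and spherical functions $\xi_i$ refer to the twisted action. \emph{All vectors below are spherical outside $S$.}

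We have $T_1\ll Q^{O(1)}$, because $\sigma_1\otimes\tilde\sigma_1$ is locally a summand of $V\otimes\tilde V$ for $V=\sigma_1\otimes\sigma_2\otimes\sigma_3$. For cuspidal $\pi_i$ we use the standard bounds \cite{HL94, BH10, Li10}
\begin{equation}\label{eq:Ad}
Q^{-\epsilon}\ll L^S(\pi_i,\mathrm{Ad},1)\ll Q^\epsilon,\qquad\sum_{\mathrm N\mathfrak n\le x,\ (\mathfrak n,S)=1}|\lambda_i(\mathfrak n)|^2\ll Q^\epsilon x.
\end{equation}
No factor $x^\epsilon$ is needed here, since a contour shift applies once $x$ exceeds a large power of $Q$.

If $\pi_3$ is cuspidal, then by \cite{HK04} there is a quaternion algebra $D$ over $\mathbb F$ on which the trilinear period does not vanish. We transfer the $\pi_i$ to $D^\times$.

If $\pi_3=\chi_1\boxplus\chi_2$, we take $D$ split, and attach to a unit section $f$ the form
$$\varphi_3=L^S(\chi_1/\chi_2,1)\,\mathrm{Eis}(f).$$
Until \S\ref{sec:end} we assume that $\chi_1/\chi_2$ is not $|\cdot|^{it}$ with $|t|<\eta_0$, where $\eta_0>0$ is fixed. Then $L^S((\chi_1/\chi_2)^{\pm1},1)\ll Q^\epsilon$.

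Let $\mathbf G=D^\times/\mathbb F^\times$ and $\mathbf X=\mathbf G(\mathbb F)\backslash\mathbf G(\mathbb A)$. Let $\Delta$ be the norm of the finite discriminant of $D$. With our measures, $\mathrm{vol}(\mathbf X)\asymp1$ uniformly in $D$. Define the seminorm
$$\|\Phi\|_{\pi_1}=\sup\Big\{\Big|\int_{\mathbf X}\varphi_1\Phi\Big|:\ \varphi_1\in\pi_1,\ \|\varphi_1\|=1\Big\}.$$
We apply Ichino's formula \cite{Ich08}, or in the Eisenstein case Rankin--Selberg unfolding and Lemma \ref{lem:RS}. No $I_v^T$ vanishes identically, and by \eqref{eq:Ad} we have, for pure tensors of unit vectors,
\begin{equation}\label{eq:Ichino}
|\mathcal L|\prod_{v\in S}\J_v(\varphi_{2,v},\varphi_{3,v})\ll Q^\epsilon\|\varphi_2\varphi_3\|_{\pi_1}^2.
\end{equation}

For $v\in S$ take $\varphi_{2,v},\varphi_{3,v}$ and $H_v$ from Theorem \ref{thm:local}. We may assume that $H_v=1$ if $D_v$ is non-split, and that $H_v$ is a power of $q_v$ if $v$ is finite. Put $H=\prod H_v\ll Q^{1+\epsilon}/T_2T_3$. Let $\varsigma_v=2$ at infinite places and $\varsigma_v=1$ at finite places, and set
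$$\Omega=\prod_{v\in S}\{\|g\|\le\varsigma_v\},\qquad\mathcal B=\prod_{v\in S}\{\|g\|\le\varsigma_v^2H_v\}.$$
Then $\mathrm{vol}(\Omega)\gg1/\Delta$ and $\mathrm{vol}(\mathcal B)\ll Q^\epsilon H/\Delta$.

We write $\E$ for the mean over $k,k'\in\Omega$ and $g\in\mathcal B$. For all $k,k'$, the set $k^{-1}\mathcal Bk'$ contains the product of the balls in \eqref{eq:local}. So \eqref{eq:Ichino} gives
\begin{equation}\label{eq:first}
\mathcal L\ll Q^\epsilon\,\frac{T_2T_3H}{\Delta}\ \E\,\|k\varphi_2\cdot gk'\varphi_3\|_{\pi_1}^2.
\end{equation}

\subsection{Distribution of mass}

Suppose for the moment that $D$ is split, with Borel subgroup $\mathrm B$. For $x=n(u)a(y)k$ put $\mathrm y(x)=|y|_{\mathbb A}$, and let $\hgt(x)=\max_{\gamma\in\mathbf G(\mathbb F)}\mathrm y(\gamma x)$. Then $\hgt\gg1$ and $\mathrm{vol}\{\hgt\ge Y\}\ll1/Y$.

\begin{lemma}\label{lem:mass}
Let $\varphi$ be any unit vector in a cuspidal $\pi_i$. Then
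$$\E_k|\varphi(xk)|^2\ll Q^\epsilon\Delta\qquad\text{for all }x\in\mathbf X.$$
If $D$ is split, then also $\int_{\hgt\ge Y}|\varphi|^2\ll Q^\epsilon/Y$.
\end{lemma}

\begin{proof}
Let $D$ be split, and let $\varphi_N$ denote the constant term, which vanishes here. Write the Whittaker function of $\varphi$ as $W_S$ times the normalized spherical function. Parseval's formula gives
\begin{equation}\label{eq:unfold}
\int\limits_{\substack{\mathrm B(\mathbb F)\backslash\mathbf G(\mathbb A)\\ \mathrm y\ge Y}}|\varphi-\varphi_N|^2\ll Q^\epsilon\int_{K_S}\int_{\mathbb F_S^\times}\frac{|W_S(a(y)k)|^2}{|y|_S}\sum_{\substack{\mathrm N\mathfrak n\le|y|_S/Y\\ (\mathfrak n,S)=1}}|\lambda_i(\mathfrak n)|^2\,d^\times y\,dk.
\end{equation}
By \eqref{eq:Ad} and the Rankin--Selberg formula for the norm, $\|W_S\|^2\ll Q^\epsilon$. The right side is thus $\ll Q^\epsilon/Y$, which proves the second claim.

For the first claim, choose the representative $x$ with $\mathrm y(x)=\hgt(x)$. The map $k\mapsto xk$ from $\Omega K^S$ to $\mathrm B(\mathbb F)\backslash\mathbf G(\mathbb A)$ lands in $\mathrm y\gg\hgt(x)$. By reduction theory its fibres have size $\ll\hgt(x)$. So the claim follows from \eqref{eq:unfold} with $Y\asymp\hgt(x)$.

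Now let $D$ be a division algebra. Since $\mathrm{vol}(\Omega)\gg1/\Delta$, it suffices to show that the map $k\mapsto xk$ from $\Omega K^S$ to $\mathbf X$ has bounded fibres. Suppose that $\gamma\in\mathbf G(\mathbb F)$, and that $x^{-1}\gamma x$ lies in $\Omega K^S$ and is close to $1$ at infinity. Then $\mathrm{tr}(\gamma)^2/\mathrm{nr}(\gamma)-4$ is an algebraic integer with small conjugates, so it is zero. As $D$ has no non-zero nilpotents, $\gamma=1$. We conclude by covering the archimedean part of $\Omega$ with $O(1)$ small sets.
\end{proof}

Let $M$ be a parameter with $c_\epsilon Q^\epsilon\le M\ll Q^{O(1)}$, where $c_\epsilon$ is large. If $\pi_3$ is cuspidal, put $\varphi_3'=\varphi_3$. If $\pi_3$ is Eisenstein, we truncate:
$$\varphi_3=\varphi_3'+r,\qquad r(x)=\sum_{\gamma\in\mathrm B(\mathbb F)\backslash\mathbf G(\mathbb F)}1_{\mathrm y(\gamma x)>M}\,\varphi_{3,N}(\gamma x).$$

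\begin{lemma}\label{lem:Eis}
Let $\pi_3$ be Eisenstein, and put $h_M=1+\hgt\cdot1_{\hgt\le AM}$ for a suitable constant $A$. Then
$$\E_k|\varphi_3'(xk)|^2\ll Q^\epsilon h_M(x),\qquad\|r\|_{L^1}^2\ll\frac{Q^\epsilon}M,\qquad\E\,\|k\varphi_2\cdot gk'r\|_{\pi_1}^2\ll\frac{Q^\epsilon}M.$$
\end{lemma}

\begin{proof}
Formula \eqref{eq:unfold} holds for $\varphi_3$, and the inner sum is now $\ll(|y|_S/Y)^{1+\epsilon}$. By \eqref{eq:moderate} and H\"older's inequality, the extra factor $|y|_S^\epsilon$ costs only $Q^{O(\epsilon)}$. As before, $\E_k|(\varphi_3-\varphi_{3,N})(xk)|^2\ll Q^\epsilon$ when $\mathrm y(x)=\hgt(x)$.

By the functional equation of $L(\chi_1/\chi_2,s)$,
$$\varphi_{3,N}=L^S(\chi_1/\chi_2,1)f+L^S(\chi_2/\chi_1,1)f^*.$$
Here $f^*$ is obtained from $f$ by normalized intertwining operators, which are unitary. Hence $\E_k|\varphi_{3,N}(xk)|^2\ll Q^\epsilon\,\mathrm y(x)$. This proves the first bound. It also shows that $\E_k|r(xk)|^2\ll Q^\epsilon\hgt(x)$, with support in $\hgt\gg M$, and the second bound follows.

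For the third bound, let $\varphi_1\in\pi_1$ be a unit vector. Then
$$\Big|\int_{\mathbf X}\varphi_1\cdot k\varphi_2\cdot gk'r\Big|^2\le\int_{\hgt\gg M}|g^{-1}\varphi_1|^2\hgt^\epsilon\cdot\int_{\mathbf X}|g^{-1}k\varphi_2|^2|k'r|^2\hgt^{-\epsilon}.$$
By Lemma \ref{lem:mass}, the first factor is $\ll Q^\epsilon/M$ for every $\varphi_1$ and $g$. The mean of the second factor over $k,k'$ is $\ll Q^\epsilon\int_{\mathbf X}\hgt^{1-\epsilon}\ll Q^\epsilon$.
\end{proof}

\subsection{Upper bounds for period integrals}

\begin{proposition}\label{prop:global}
We have
$$\E\,\|k\varphi_2\cdot gk'\varphi_3\|_{\pi_1}^2\ll Q^\epsilon\left(M^{-1}+\Delta M^2H^{-1/2+\vartheta}\right).$$
\end{proposition}

By Lemma \ref{lem:Eis}, it suffices to prove this with $\varphi_3'$ in place of $\varphi_3$. We write $\varphi_2'=\varphi_2$ and $\Phi=k\varphi_2'\cdot gk'\varphi_3'$.

\subsubsection{Amplification}

For $v\notin S$ and $q=q_v$,
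$$\xi_1(a(\varpi_v))=\frac{q^{1/2}\lambda_1(v)}{q+1},\qquad\xi_1(a(\varpi_v^2))=\frac{\lambda_1(v)^2-1-q^{-1}}{q+1}.$$
So there are $j\in\{1,2\}$ and a set $\mathcal P$ of $\gg M/\log M$ places $v\notin S$ with $M\le q_v\le2M$ and $|\xi_1(a(\varpi_v^j))|\gg M^{-j/2}$. Let $\tau_v$ be the invariant probability measure on $K_va(\varpi_v^j)K_v$, and put
$$\sigma=\frac1{|\mathcal P|}\sum_{v\in\mathcal P}\xi_1(a(\varpi_v^j))^{-1}\tau_v.$$
This measure is real and symmetric, and it fixes every $\varphi_1$. Hence $\|\Phi\|_{\pi_1}\le\|\sigma\Phi\|_{L^2}$. The measure $|\sigma*\sigma|$ gives mass
\begin{equation}\label{eq:masses}
\begin{aligned}
&\ll|\mathcal P|^{-2}M^j&&\text{to the double coset of }a(\varpi_v^j\varpi_w^j),\quad v\ne w,\\
&\ll|\mathcal P|^{-2}M^i&&\text{to the double coset of }a(\varpi_v^{2i}),\quad0\le i\le j.
\end{aligned}
\end{equation}

Define functions on $\mathbf X$ by $\Gamma_i^u=\E_k\,k(u\varphi_i'\cdot\overline{\varphi_i'})$, and let $\mathcal A$ be the operator of averaging over $\mathcal B$. Since $u$ commutes with $k,k'$ and $g$, we obtain
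\begin{equation}\label{eq:amp}
\E\,\|\Phi\|_{\pi_1}^2\le\int\Big(\int_{\mathbf X}\Gamma_2^u\cdot\mathcal A\Gamma_3^u\Big)\,d(\sigma*\sigma)(u).
\end{equation}
We split the inner integral according to the decomposition of $L^2(\mathbf X)$ into the span of the quadratic characters $\omega\circ\mathrm{nr}$ and its orthogonal complement $L_0^2(\mathbf X)$.

\subsubsection{The finite contribution}

A character $\omega$ contributes at most a constant times $\prod_{i=2,3}|\langle u\varphi_i',\omega\varphi_i'\rangle|$. The factor with $i=2$ vanishes unless $\pi_2\otimes\omega\cong\pi_2$. There are at most four such $\omega$, all unramified outside $S$. For them $|\langle u\varphi_i,\omega\varphi_i\rangle|\le|\xi_i(u)|$ whenever $\pi_i$ is cuspidal.

If $\pi_3$ is Eisenstein, then $\varphi_3'$ has norm $\ll Q^\epsilon$ and is orthogonal to cusp forms. Its continuous spectrum is tempered. Its components along characters are those of $-r$, since unitary Eisenstein series are orthogonal to characters. Only $O(Q^\epsilon)$ characters can occur. By Lemma \ref{lem:Eis}, they contribute $\ll Q^\epsilon/M$ to $\langle u\varphi_3',\omega\varphi_3'\rangle$.

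Let $m_{i,v}\ge1$ be the larger modulus of the two Satake parameters of $\pi_{i,v}$. Then $|\xi_i(a(\varpi_v^l))|\ll(m_{i,v}M^{-1/2})^l$ for $l\le4$. We have $m_{i,v}\ll M^\vartheta$ and $m_{i,v}\le1+|\lambda_i(v)|$. So by \eqref{eq:Ad} the mean $\E_vm_{i,v}^2$ over $\mathcal P$ is $\ll Q^\epsilon$. In the Eisenstein case $m_{3,v}=1$.

In both cases, the first line of \eqref{eq:masses} therefore contributes
$$\ll Q^\epsilon\Big(M^{-j}\big(\E_v\,m_{2,v}^jm_{3,v}^j\big)^2+M^{-1}\big(\E_v\,m_{2,v}^j\big)^2\Big)\ll Q^\epsilon\big(M^{-1}+M^{-2+4\vartheta}\big).$$
The second line contributes
$$\ll\frac{Q^\epsilon}{M}\sum_{i\le2}M^{2i\vartheta}\big(M^{-i+2i\vartheta}+M^{-1}\big).$$
Since $4\vartheta<1$, the finite contribution to \eqref{eq:amp} is $\ll Q^\epsilon/M$.

\subsubsection{The generic contribution}

At split places, the constituents of $L_0^2(\mathbf X)$ are $\vartheta$-tempered. Their spherical functions are thus $\ll\|g\|^{-1/2+\vartheta+\epsilon}$. As $\mathcal B$ is bi-$K$-invariant at these places, the norm of $\mathcal A$ on $L_0^2(\mathbf X)$ is $\ll Q^\epsilon H^{-1/2+\vartheta}$.

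By the Cauchy--Schwarz inequality in $k$, we have $\|\Gamma_i^u\|_{L^2}^2\le\langle u\Gamma_i^1,\Gamma_i^1\rangle$. For cuspidal $\pi_i$, Lemma \ref{lem:mass} and $\int\Gamma_i^1=1$ give
$$\|\Gamma_i^u\|_{L^2}^2\ll Q^\epsilon\Delta,$$
uniformly in $u$. For Eisenstein $\pi_3$ we have $\|h_M\|_{L^1}\ll\log M$ and $\|h_M\|_{L^2}^2\ll M$. Lemma \ref{lem:Eis} and the same decay of spherical functions give
$$\|\Gamma_3^u\|_{L^2}^2\ll Q^\epsilon\langle uh_M,h_M\rangle\ll Q^\epsilon\big(1+M\|u\|^{-1/4}\big).$$

For $j=2$, the first line of \eqref{eq:masses} has total mass $\ll M^2$, and there $\|u\|\asymp M^4$. All other $u$ have total mass $\ll Q^\epsilon M$. Therefore
$$\int\|\Gamma_2^u\|_{L^2}\|\Gamma_3^u\|_{L^2}\,d|\sigma*\sigma|(u)\ll Q^\epsilon\Delta\big(M^2+M^{3/2}\big).$$
The generic contribution is thus $\ll Q^\epsilon\Delta M^2H^{-1/2+\vartheta}$, and Proposition \ref{prop:global} is proved.

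\subsection{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine \eqref{eq:first} with Proposition \ref{prop:global}, and take $M=c_\epsilon Q^\epsilon H^\delta$. Since $3\delta=\frac12-\vartheta$,
$$\mathcal L\ll Q^\epsilon T_2T_3H\left(M^{-1}+M^2H^{-3\delta}\right)\ll Q^\epsilon T_2T_3H^{1-\delta}.$$
As $H\ll Q^{1+\epsilon}/T_2T_3$, this is \eqref{eq:main}.

It remains to treat $\chi_1/\chi_2=|\cdot|^{it}$ with $|t|<\eta_0$. The function $z\mapsto L(\pi_1\otimes\pi_2\otimes\chi_1,\frac12+iz)^2$ is holomorphic and $\ll Q^{O(1)}$ on $|z|\le\frac14$. On the real segments $\eta_0\le|z|\le\frac14$ it obeys \eqref{eq:main}, by the case already proved applied to $\chi_1|\cdot|^{iz}\boxplus\chi_2|\cdot|^{-iz}$. In the disc slit along these segments, the harmonic measure of the circle seen from $0$ tends to zero with $\eta_0$. The two-constants theorem gives \eqref{eq:main} at $z=0$, if $\eta_0$ is small in terms of $\epsilon$.
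\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write $C_v=C(\pi_{1,v}\otimes\pi_{2,v})$. At a finite place, \cite{BH97} and Lemma \ref{lem:cond}(2) give
$$C(\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v})\le C_v^2C(\pi_{3,v})^4,\qquad T_{2,v}^2\le C_v\,C(\pi_{3,v})^3,\qquad T_{3,v}\le C(\pi_{3,v}).$$
At an infinite place the same bounds hold up to constants. For the middle one, note that the four parameters of $\pi_{1,v}\otimes\pi_{2,v}$ form two pairs, each with difference $2\nu_2$. Hence $Q\ll C(\pi_3)^{5/2}C(\pi_1\otimes\pi_2)^{1/2}$. Inserting this in $Q^{1-\delta+\epsilon}(T_2T_3)^\delta$ gives the first bound. For the second, take $\pi_3=|\cdot|^{it}\boxplus(\omega_1\omega_2)^{-1}|\cdot|^{-it}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levelone}]
We may assume that $X=\max_j|\nu_j|$ is large. Then $|\nu_1\pm\nu_2|\ge2|\nu_3|$, so the conductor $C$ satisfies
$$X^2\gg C^{1/4}\asymp|\nu_1+\nu_2||\nu_1-\nu_2|\gg X^{1+\eta}|\nu_3|\gg X^\eta T_2T_3.$$
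Thus $Q\asymp C^{1/4}$ and $Q/T_2T_3\gg C^{\eta/8}$. The claim follows from \eqref{eq:main}, since $\frac18\cdot\frac{25}{192}>\frac1{62}$.
\end{proof}

\end{document}
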